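\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title[Stoner ferromagnetism]{Stoner Ferromagnetism in a Fermi Gas with Finite-Range Repulsion}
\author{Claude}
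\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuum Fermi gas in $d\geq2$ dimensions, in which opposite spins repel each other over a long but finite distance, is ferromagnetic whenever Stoner's criterion holds. The result is valid down to zero temperature. The proof is a Peierls argument in which the time-ordered trace inequality of Frank, Lieb and Seiringer takes the place of a positive path measure.
\end{abstract}


\maketitle

\section{Introduction}

We study a gas of fermions with spin $\up$ or $\dn$ on the torus $\Lambda=(\R/L\Z)^d$. On the Fock space over $L^2(\Lambda;\C^2)$ its Hamiltonian is
\begin{equation}\label{eq:ham}
H=\sum_{\alpha}(-\Delta_\alpha-\mu)+\sum_{\alpha:\,\sigma_\alpha=\up}\ \sum_{\alpha':\,\sigma_{\alpha'}=\dn}R^{-d}\,v\Big(\frac{x_\alpha-x_{\alpha'}}R\Big)\,,
\end{equation}
where $x_\alpha$ and $\sigma_\alpha$ are the position and spin of particle $\alpha$. The function $v\geq0$ is continuous, even and compactly supported, and it is positive on $[-3,3]^d$. (If $v(0)>0$, the last condition only fixes the unit in which $R$ is measured.) The repulsion has range of order $R$ and strength $g:=\int v$. We write $\langle\,\cdot\,\rangle$ for the Gibbs state of $H$ at temperature $T=1/\beta$, and $N_\up$, $N_\dn$ for the two particle numbers. The Hamiltonian is symmetric under the exchange of $\up$ and $\dn$.

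In 1938 Stoner \cite{St} proposed a mean-field theory of ferromagnetism for itinerant fermions. To recall it, let
\[
P_T(\nu)=T\int_{\R^d}\log\big(1+e^{(\nu-\xi^2)/T}\big)\frac{d\xi}{(2\pi)^d}\,,\qquad P_0(\nu)=\int_{\R^d}(\nu-\xi^2)_+\frac{d\xi}{(2\pi)^d}
\]
be the pressure of the ideal spinless Fermi gas. Let $\varrho_T=P_T'$ be its density and $f_T(a)=\sup_\nu(\nu a-P_T(\nu))$ its free energy. The densities $a,b\geq0$ of the two spins are supposed to minimize
\begin{equation}\label{eq:phi}
\Phi(a,b)=f_T(a)+f_T(b)-\mu(a+b)+g\,ab\,.
\end{equation}
Let $\nu_0$ be the solution of $\nu_0=\mu-g\varrho_T(\nu_0)$. The unpolarized state $a=b=\varrho_T(\nu_0)$ is unstable if
\begin{equation}\label{eq:stoner}
g\,\varrho_T'(\nu_0)>1\,.
\end{equation}
This is \emph{Stoner's criterion}. At $T=0$ it is understood to include $\mu>0$, and $\varrho_0'(\nu_0)$ is the density of states at the Fermi energy. When it holds, $\Phi$ has exactly two minimizers, $(a_*,b_*)$ and $(b_*,a_*)$ with $a_*>b_*$ (Lemma \ref{stoner}). For the role of this theory in two-component atomic gases see \cite{MZB}.

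Mean-field theories of this type become exact if one lets $R\to\infty$ \emph{after} $L\to\infty$, as shown for the van der Waals theory by Lebowitz and Penrose \cite{LP} and, in the quantum case, by Lieb \cite{L}. Such limit theorems do not tell whether there is a phase transition for any finite $R$. For a Fermi gas this question has, to our knowledge, remained open. We answer it in the whole region \eqref{eq:stoner}.

\begin{theorem}\label{main}
Let $d\geq2$, assume that \eqref{eq:stoner} holds at a temperature $T_*\geq0$, and let $a_*>b_*$ be the corresponding densities. For every $\eta>0$ there are $R_0$ and $\epsilon>0$ such that
\begin{equation}\label{eq:main}
\bigg\langle\,\Big|\frac{\max\{N_\up,N_\dn\}}{|\Lambda|}-a_*\Big|+\Big|\frac{\min\{N_\up,N_\dn\}}{|\Lambda|}-b_*\Big|\,\bigg\rangle\leq\eta
\end{equation}
for all $R\geq R_0$, all $T>0$ with $|T-T_*|\leq\epsilon$, and all $L=nR$ with integer $n\geq n_0$. The number $n_0$ depends only on $v$.
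\end{theorem}

The point is that $R_0$ does not depend on $L$. Put $M_*:=a_*-b_*$ and take $\eta<M_*$. Then $\langle|N_\up-N_\dn|\rangle\geq(M_*-\eta)|\Lambda|$, which is long-range order. Since $N_\up-N_\dn$ commutes with $H$, spin symmetry and Jensen's inequality give
\[
\frac{T}{|\Lambda|}\log\frac{\Tr e^{-\beta(H-h(N_\up-N_\dn))}}{\Tr e^{-\beta H}}\geq(M_*-\eta)|h|-\frac{T\log2}{|\Lambda|}\,.
\]
Hence the infinite-volume pressure is not differentiable in the magnetic field at $h=0$. If $T_*=0$, one value of $R$ serves for all small temperatures, and \eqref{eq:main} passes to the limit $T\to0$.

For $d=2$ the limit $R\to\infty$ is, by scaling, the limit of high density with a fixed potential, and \eqref{eq:stoner} at $T=0$ reads $g>4\pi$. So the planar gas with $R=1$ and any $v$ as above with $\int v>4\pi$ is ferromagnetic whenever $\mu$ is large and $T/\mu$ is small.

Let us compare this with earlier work. For classical particles, the separation of two mutually repelling species was proved by Ruelle \cite{R1} and Lebowitz and Lieb \cite{LL}; see also \cite{GH}. The persistence of mean-field transitions at long but finite range was proved for Ising spins in \cite{CPr,BZ} and for classical continuum systems in \cite{LMP,DMPV}. Closest to our theorem are the results of Cassandro and Picco \cite{CPi} and Ioffe \cite{I} on the quantum Widom--Rowlinson model. They rest on path measures with positive weights, which Fermi statistics does not provide. Quantum Pirogov--Sinai theory \cite{BKU,DFF}, and the recent argument of Yin and Lucas \cite{YL}, which needs no gap, treat perturbations of classical lattice Hamiltonians. In \eqref{eq:ham} the kinetic energy is not a perturbation, and the phases are expected to have Fermi surfaces. The known theorems on itinerant ferromagnetism mainly concern ground states of special Hubbard models; see \cite{T}. Those models are invariant under spin rotations, whereas the symmetry broken here is discrete.

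Our starting point is an idea of Frank, Lieb and Seiringer \cite{FLS}. In their bound on the number of bound states for matrix-valued potentials, they keep non-commuting factors in time order and use H\"older's inequality for traces to pass to traces in which time is frozen. We use this to bound the probability of a contour by a difference of \emph{free energies} (Proposition \ref{holder}). Free energies can be compared by the variational principle, for which signs in the path integral do not matter. The Peierls spin flip then becomes the construction of a trial state (Proposition \ref{surgery}). We need no cluster expansion, reflection positivity or decay of correlations.

\section{Time ordering and exponential moments}

For a self-adjoint operator $A$ let $F(A):=-T\log\Tr e^{-\beta A}$. For Hermitian matrices, the exponential case of \cite[Prop.~3.1]{FLS} comes from the inequality
\begin{equation}\label{eq:fls}
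\big|\Tr e^{A_1}\cdots e^{A_n}\big|\leq\prod_{j=1}^n\big(\Tr e^{nA_j}\big)^{1/n}\,.
\end{equation}
Now let $W$ be a real function of the particle configuration, and let $\nabla$ be the gradient in all positions. The operator $U(t)=e^{tW}e^{-tH}$ solves $U'=-(e^{tW}He^{-tW}-W)U$, and the real part of the operator in parentheses is
\[
H(t):=H-W-t^2|\nabla W|^2\,.
\]
Thus $e^{\tau W}e^{-\beta H}=U(\tau)e^{-(\beta-\tau)H}$ is a time-ordered product, and \eqref{eq:fls} takes the following form. We write $N=N_\up+N_\dn$.

\begin{proposition}\label{holder}
Let $W$ be bounded, and Lipschitz for each particle number, with $|\nabla W|^2\leq CN$. Then for $0<\tau\leq\beta$
\begin{equation}\label{eq:holder}
\log\big\langle e^{\tau W}\big\rangle\leq\int_0^\tau\big(F(H)-F(H(t))\big)\,dt\,.
\end{equation}
\end{proposition}

\begin{proof}
As in the usual proof of H\"older's inequality for traces, we use antisymmetric tensor powers. Since $v\geq0$, the operator $H-CN$ has a trace class semigroup for every $C$. Hence $H(t)$ has eigenvalues $\lambda_1(t)\leq\lambda_2(t)\leq\ldots$, and $e^{tW}$ preserves the form domain of $H$.

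Let $\Psi$ belong to the $j$-th antisymmetric power of Fock space, and put $\Psi_t=U(t)^{\otimes j}\Psi$. We use the identity
\[
\re\,\nabla\big(e^{2tW}\psi\big)\cdot\nabla\overline\psi=\big|\nabla\big(e^{tW}\psi\big)\big|^2-t^2|\nabla W|^2\big|e^{tW}\psi\big|^2
\]
in each of the $j$ factors. For $t>0$ it gives
\[
\frac12\frac d{dt}\|\Psi_t\|^2=-\sum_{i=1}^j\big(\Psi_t,H(t)^{(i)}\Psi_t\big)\leq-\sum_{i=1}^j\lambda_i(t)\,\|\Psi_t\|^2\,,
\]
where $H(t)^{(i)}$ acts on the $i$-th factor. So the product of the $j$ largest singular values of $U(\tau)$ is at most $\prod_{i\leq j}\exp(-\int_0^\tau\lambda_i)$, for every $j$. Such inequalities for products imply the corresponding ones for sums of positive powers \cite[Ch.~1]{S}. With H\"older's inequality for sums we obtain, for the Schatten norm,
\[
\|U(\tau)\|_{\beta/\tau}^{\beta/\tau}\leq\sum_i\exp\Big(-\frac\beta\tau\int_0^\tau\lambda_i(t)\,dt\Big)\leq\exp\Big(\frac1\tau\int_0^\tau\log\Tr e^{-\beta H(t)}\,dt\Big)\,.
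\]
Finally, $\Tr e^{\tau W}e^{-\beta H}\leq\|U(\tau)\|_{\beta/\tau}\,e^{-(\beta-\tau)F(H)}$ by H\"older's inequality for traces \cite[Thm.~2.8]{S}.
\end{proof}

The identity for the gradients is the one behind Agmon's estimates \cite{A}. Exponential localization, in a different form, was introduced into the quantum Peierls argument by Fr\"ohlich and Lieb \cite{FL}.

\section{Stoner's functional}

From now on $d,v,\mu,T_*$ are as in Theorem \ref{main}, and $P,\varrho,f,\Phi$ refer to the temperature $T_*$. The letters $C,c$ denote positive constants that depend only on these data and on cut-off functions fixed below. We put $\phi(a):=1+a^{1+2/d}$. Recall that $f_T(a)$ is continuous in $(T,a)\in[0,\infty)^2$, and that $f_T(a)/\phi(a)$ tends to a positive constant as $a\to\infty$, uniformly for bounded $T$.

\begin{lemma}\label{stoner}
The function $\Phi$ has exactly two minimizers, $(a_*,b_*)$ and $(b_*,a_*)$ with $a_*>b_*$. Put $e:=\Phi-\min\Phi$, $p(a):=e(a,b_*)$ and $q(b):=e(a_*,b)$. Then for all $a,b\geq0$
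\begin{gather}
e(a,b)\geq c\,\min\{p(a)+q(b),\ q(a)+p(b)\}\,,\label{eq:coerc}\\
|a-a_*|\leq C\big(p(a)^{1/2}+p(a)\big)\,,\qquad|b-b_*|\leq C\big(q(b)^{1/2}+q(b)\big)\,,\label{eq:pq}\\
c\,\phi\leq\max\{p,q\}\leq C\phi\,,\qquad\phi\leq C\big(1+\min\{p,q\}\big)\,.\label{eq:growth}
\end{gather}
\end{lemma}

\begin{proof}
Minimizers exist because $\Phi\to\infty$ at infinity. For fixed $b$ the unique minimizer in $a$ is $\psi(b):=\varrho(\mu-gb)$, a non-increasing function of $b$. So every minimizer solves $a=\psi(b)$, $b=\psi(a)$. The only solution with $a=b$ is $a=\rho_0:=\varrho(\nu_0)$. It is not a minimizer, since the Hessian there has the eigenvalue $1/\varrho'(\nu_0)-g<0$.

Consider any solution with $a>b$, and put $\nu_1=\mu-gb$ and $\nu_2=\mu-ga$. Then $\nu_1-\nu_2=g(\varrho(\nu_1)-\varrho(\nu_2))$, so the mean of $\varrho'$ over $[\nu_2,\nu_1]$ is $1/g$. We claim that $\varrho$ is $C^1$ near $\nu_1$ and $\nu_2$ and that
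\begin{equation}\label{eq:nondeg}
g^2\varrho'(\nu_1)\varrho'(\nu_2)<1\,.
\end{equation}
If $d=2$ and $T_*=0$, then $\varrho'=(4\pi)^{-1}\one_{(0,\infty)}$ and $g>4\pi$. Hence $\nu_2<0<\nu_1$, and the claim is clear. In all other cases $\varrho'$ is a multiple of $\nu^{d/2-1}\one_{\{\nu>0\}}$, convolved with $\cosh^{-2}(\nu/2T_*)$ if $T_*>0$. It is therefore continuous, log-concave, and strictly increasing where it is positive. If $\varrho'(\nu_2)>0$, its mean over $[\nu_2,\nu_1]$ is at least the logarithmic mean of its values at the end points, and this exceeds their geometric mean. If $\varrho'(\nu_2)=0$, there is nothing to prove. (This is a form of the negative Schwarzian condition of one-dimensional dynamics \cite{Si}.)

The solutions with $a>b$ correspond to the zeros of $\psi(\psi(a))-a$ in $(\rho_0,\infty)$. By \eqref{eq:nondeg} this continuous function has a negative derivative at each such zero, so there is at most one. This proves the first assertion.

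Now let $\nu_1,\nu_2$ belong to $(a_*,b_*)$. Choose $\alpha_j>\varrho'(\nu_j)$ with $g^2\alpha_1\alpha_2<1$. For small $|t|$,
\[
p(a)=f(a)-\nu_1a+P(\nu_1)\geq ta-P(\nu_1+t)+P(\nu_1)\geq t(a-a_*)-\tfrac12\alpha_1t^2\,.
\]
Thus $p(a)\geq(a-a_*)^2/2\alpha_1$ near $a_*$, and likewise $q(b)\geq(b-b_*)^2/2\alpha_2$ near $b_*$. It follows that near $(a_*,b_*)$
\[
e(a,b)=p(a)+q(b)+g(a-a_*)(b-b_*)\geq\big(1-g\sqrt{\alpha_1\alpha_2}\big)\big(p(a)+q(b)\big)\,.
\]
The other minimizer is treated by symmetry. Away from both, $e(a,b)\geq c(\phi(a)+\phi(b))$. Also $p,q\leq C\phi$, with $p\geq c\phi$ away from $a_*$ and $q\geq c\phi$ away from $b_*$. These facts give \eqref{eq:coerc}--\eqref{eq:growth}.
\end{proof}

Next we coarse-grain on two scales, as in \cite{LP,CPr}. Divide $\Lambda$ into the \emph{blocks} $R(B+[0,1)^d)$, $B\in\Lat:=(\Z/n\Z)^d$. Distances in $\Lat$ are taken in the maximum norm. An \emph{edge} joins two \emph{neighbors}, that is, blocks with a common face. Fix a smooth $\theta\geq0$ supported in $[\frac14,\frac34]^d$ with $\int\theta=1$. Identifying $\up,\dn$ with $+1,-1$, we define the block magnetization
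\[
m_B:=R^{-d}\sum_\alpha\sigma_\alpha\,\theta(x_\alpha/R-B)\,.
\]
If $N_B$ is the number of particles in the support of $\theta(\cdot/R-B)$, then
\begin{equation}\label{eq:grad}
|\nabla m_B|^2\leq CR^{-2d-2}N_B\,.
\end{equation}
For $B\neq B'$ the gradients of $m_B$ and $m_{B'}$ are orthogonal.

Divide each block into $k^d$ \emph{cells} of side $\ell=R/k$, where $k\geq2$ is an integer and $R$ is so large that $\ell\geq16$. Let $\sum_i\zeta_i^2=1$ be a smooth partition of unity, indexed by the cells, with $\sum_i|\nabla\zeta_i|^2\leq C/\ell$. We take the $\zeta_i$ to be translates of one function, with $\zeta_i$ supported in the cube of side $\ell+2\sqrt\ell$ concentric with cell $i$.

A state defines a probability distribution of particle configurations. Given the configuration, we \emph{assign} each particle independently to a cell, choosing $i$ with probability $\zeta_i(x_\alpha)^2$. We write $\E$ for the joint expectation. Let $\ell^da_i$ and $\ell^db_i$ be the numbers of $\up$ and $\dn$ particles assigned to $i$. With $\av$ denoting the average over cells, put
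\begin{gather*}
D_B^+:=\av_{i\in B}\big(p(a_i)+q(b_i)\big)\,,\qquad D_B^-:=\av_{i\in B}\big(q(a_i)+p(b_i)\big)\,,\\
E_B:=\sum_{B'}\ \av_{i\in B,\,j\in B'}\big(e(a_i,b_j)+e(a_j,b_i)\big)\,,
\end{gather*}
where $B'$ runs over $B$ and its neighbors. Thus $D_B^\pm$ measures the distance from the two phases, and $E_B$ is a local excess energy.

\begin{lemma}\label{blocks}
There is $k_0$ such that for $k\geq k_0$ the following statements hold almost surely, with constants independent of $k$ and $R$.
\begin{enumerate}
\item[(a)] $\av_{i\in B}(\phi(a_i)+\phi(b_i))+D_B^\pm+R^{-d}N_B\leq C(1+E_B)$.
\item[(b)] If $\pm m_B\geq0$, then $D_B^\pm\leq CE_B$.
\item[(c)] $E_B\geq c$, unless $m_B$ and the magnetizations of all neighbors of $B$ have the same sign and have modulus greater than $M_*/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $a_i$ positive if $p(a_i)\leq q(a_i)$, and call $b_j$ positive if $q(b_j)\leq p(b_j)$. Otherwise call them negative. Put $u=\min\{p,q\}$. By \eqref{eq:coerc} and \eqref{eq:growth},
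\begin{equation}\label{eq:types}
e(a_i,b_j)\geq c\,\big(u(a_i)+u(b_j)+\one[\text{exactly one of $a_i,b_j$ is negative}]\big)\,.
\end{equation}
With \eqref{eq:growth} this gives (a), because the particles counted by $N_B$ are assigned to cells of $B$.

Let $B'$ be a neighbor of $B$, and consider the four families $(a_i)_{i\in B'}$, $(b_i)_{i\in B}$, $(a_i)_{i\in B}$, $(b_i)_{i\in B'}$. Consecutive families are paired in $E_B$. By \eqref{eq:types} the average of $u$ over each family is at most $CE_B$. If $x$ and $y$ are the fractions of negative members in two consecutive families, then
\[
\tfrac12\min\{x+y,\,2-x-y\}\leq x(1-y)+y(1-x)\leq CE_B\,.
\]
Hence either all four fractions are at most $CE_B$, or all are at least $1-CE_B$. Since $\max\{p,q\}\leq C(1+u)$, we conclude that
\begin{equation}\label{eq:either}
D_B^++D_{B'}^+\leq CE_B\qquad\text{or}\qquad D_B^-+D_{B'}^-\leq CE_B\,.
\end{equation}

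The function $\theta(\cdot/R-B)$ varies by at most $C/k$ on the support of $\zeta_i$, and its values at the centers of the cells of $B$ have average $1+O(1/k)$. So \eqref{eq:pq} implies
\[
|m_B\mp M_*|\leq C\big(k^{-1}+(D_B^\pm)^{1/2}+D_B^\pm\big)\,.
\]
For large $k$, therefore, $|m_B\mp M_*|\geq M_*/2$ forces $D_B^\pm\geq c$. Together with \eqref{eq:either} this proves (c). If $m_B\geq0$, then $D_B^-\geq c$. So either the first alternative in \eqref{eq:either} holds, or $E_B\geq c$ and we can use (a). This proves (b) for the upper sign, and the lower sign is symmetric.
\end{proof}

\section{Two free energy estimates}

We call a density matrix $\Gamma$ on Fock space \emph{admissible} if it commutes with $N$, has finite kinetic energy and satisfies $\Tr N^2\Gamma<\infty$. Its entropy $\Ent(\Gamma)$ is then finite. Gibbs' variational principle states that
\[
\F(\Gamma):=\Tr H\Gamma-T\Ent(\Gamma)\geq F(H)\,.
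\]
We improve this when $\Gamma$ has excess energy in a set $A$ of blocks. The hypothesis is that near $A$ the magnetization follows a sign pattern $s$ that changes only at $A$.

\begin{proposition}\label{surgery}
There are $c_1>0$ and $\vartheta\in(0,1)$ with the following property. For every $\delta>0$ there are integers $K\geq1$ and $k\geq k_0$ such that, if $R$ is large enough and $T$ is close enough to $T_*$, the following holds for all $n\geq n_0$.

Let $A\subset\Lat$ be non-empty and put $r_B:=\dist(B,A)$. Let $s:\Lat\to\{\pm1\}$ be constant along every edge that has no end point in $A$. Let $\Gamma$ be an admissible state in which, almost surely, $s_Bm_B\geq0$ whenever $0<r_B\leq K$. Then
\begin{equation}\label{eq:surgery}
\F(\Gamma)\geq F(H)+c_1R^d\sum_B\vartheta^{r_B}\,\E E_B-\delta R^d|A|\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $J_{ij}$ and $J^+_{ij}$ be $k^{-d}$ times the infimum and the supremum of $v((x-y)/R)$, for $x$ and $y$ in the cubes of side $2\ell$ concentric with cells $i$ and $j$. There is an integer $r_0\geq2$, depending only on $v$, such that $J^+_{ij}=0$ if the blocks of $i$ and $j$ are more than $r_0$ apart. We take $n_0=4r_0+4$. The matrices $J$ and $J^+$ are symmetric, and
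\[
\sum_jJ_{ij}\leq g\leq\sum_jJ^+_{ij}\,,\qquad\omega_k:=\sum_j(J^+_{ij}-J_{ij})\to0\quad\text{as }k\to\infty\,.
\]
Moreover, $J_{ij}\geq ck^{-d}$ for cells in equal or neighboring blocks.

Fix an integer $r\geq2r_0$, let $I$ be the set of cells in the blocks with $r_B\leq r$, and put
\[
\mathcal E:=\sum_{B:\,r_B\leq r+r_0}(1+\E E_B)\,.
\]
We shall remove the particles assigned to $I$, flip the remaining spins where $s=-1$, and refill $I$ with the phase $(a_*,b_*)$. Below, $o(1)$ tends to zero as $R\to\infty$ and $T\to T_*$ with $k$ fixed, uniformly in $n,A,s,r$ and $\Gamma$.

\emph{Step 1. Removing particles.} We use localization in Fock space; see \cite{HLS,Le}. Put $\zeta_{\rm out}=(\sum_{i\notin I}\zeta_i^2)^{1/2}$. The map $\psi\mapsto\zeta_{\rm out}\psi\oplus\bigoplus_{i\in I,\sigma}\zeta_i\psi_\sigma$ is an isometry on the one-particle space. Its second quantization carries $\Gamma$ to a state of the same entropy on a tensor product of Fock spaces. In this state the particles are distributed among the factors exactly as in our random assignment.

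Let $\Gamma_{\rm out}$ and $\Gamma_{i\sigma}$ be the reduced states. Each commutes with its particle number. By subadditivity, their entropies add up to at least $\Ent(\Gamma)$. By the IMS formula and Lemma \ref{blocks}(a), their kinetic energies add up to at most that of $\Gamma$ plus $C\ell^{-1}R^d\mathcal E$.

The state $\Gamma_{i\up}$ describes spinless fermions in a Dirichlet cube of volume $\kappa\ell^d$, where $\kappa=(1+2/\sqrt\ell)^d$. Comparing the sum over the Dirichlet eigenvalues with an integral, we see that the ideal gas in this cube has pressure at most $P_T(\nu)$, for every $\nu$. Its free energy with $\ell^da$ particles is therefore at least $\kappa\ell^df_T(a/\kappa)$. By the properties of $f_T$ recalled above,
\[
\kappa f_T(a/\kappa)\geq f(a)-o(1)\phi(a)\qquad\text{for all }a\geq0\,.
\]
The distribution of the particle number has entropy at most $1+\log(1+\ell^d\,\E a_i)$. Hence the kinetic energy of $\Gamma_{i\up}$ minus $T\Ent(\Gamma_{i\up})$ is at least
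\[
\ell^d\,\E f(a_i)-o(1)\,\ell^d\,\E\phi(a_i)\,.
\]
The same holds for $\Gamma_{i\dn}$, with $b_i$ in place of $a_i$.

\emph{Step 2. The trial state.} In $\Gamma_{\rm out}$ we exchange $\up$ and $\dn$ in all blocks with $s_B=-1$. If $r_B>r$, then $s$ is constant on the blocks within distance $2r_0$ of $B$. So the exchange does not alter the entropy or the kinetic energy of $\Gamma_{\rm out}$, nor the interaction among its particles.

For $i\in I$, the open cube of side $\ell-2\sqrt\ell$ concentric with cell $i$ does not meet the support of $\zeta_{\rm out}$. We fill it with $\lfloor a_*\ell^d\rfloor$ particles of spin $\up$ and $\lfloor b_*\ell^d\rfloor$ of spin $\dn$. We put them in the canonical states of the ideal gas at temperature $T_*$ with Dirichlet boundary conditions, or in ground states if $T_*=0$. The thermodynamic limit for the ideal gas \cite{R2} shows that their kinetic energy minus $T$ times their entropy is $\ell^d(f(a_*)+f(b_*)+o(1))$. Let $\Gamma'$ be the antisymmetrized product of all these states and the flipped $\Gamma_{\rm out}$. The supports are disjoint, so entropies and kinetic energies add.

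Put $(a_i',b_i')=(a_*,b_*)$ for $i\in I$. For $i\notin I$, put $(a_i',b_i')=(a_i,b_i)$ or $(b_i,a_i)$ according as $s=1$ or $s=-1$ on the block of $i$. Write $\tilde f(a)=f(a)-\mu a$, and let $\sum'$ be the sum over the ordered pairs $(i,j)$ with $i\in I$ or $j\in I$. Steps 1 and 2 and Lemma \ref{blocks}(a) give
\begin{equation}\label{eq:compare}
\begin{split}
\F(\Gamma')-\F(\Gamma)\leq{}&\ell^d\,\E\sum_{i\in I}\big(\tilde f(a_*)+\tilde f(b_*)-\tilde f(a_i)-\tilde f(b_i)\big)\\
&+\ell^d\,\E\sum\nolimits'\big(J_{ij}^+a_i'b_j'-J_{ij}a_ib_j\big)+o(1)R^d\mathcal E\,.
\end{split}
\end{equation}

\emph{Step 3. The gain.} In each product $a_i'b_j'$ at least one factor equals $a_*$ or $b_*$. So we may replace $J^+$ by $J$ at the cost of $C\omega_kR^d\mathcal E$. At the same cost we may multiply the first sum in \eqref{eq:compare} by $g^{-1}\sum_jJ_{ij}$. Now use the symmetry of $J$, and the fact that $\tilde f(a_i')+\tilde f(b_i')=\tilde f(a_i)+\tilde f(b_i)$ for $i\notin I$. Since $F(H)\leq\F(\Gamma')$, the result is
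\[
\frac{F(H)-\F(\Gamma)}{R^d}\leq\frac1{gk^d}\,\E\sum\nolimits'J_{ij}\big(e(a_i',b_j')-e(a_i,b_j)\big)+\delta_1\mathcal E\,,
\]
where $\delta_1=C\omega_k+o(1)$.

The terms $-e(a_i,b_j)$ are all non-positive, and together they contribute at most $-c\sum_{r_B<r}\E E_B$. The terms $e(a_i',b_j')$ vanish if both cells are in $I$. If $i\in I$ and $j\notin I$, then $e(a_i',b_j')+e(a_j',b_i')=p(a_j')+q(b_j')$. So these terms contribute at most the sum of $\E D_B^{s_B}$ over the blocks with $r<r_B\leq r+r_0$. By the hypothesis on $\Gamma$ and Lemma \ref{blocks}(a),(b), such blocks satisfy $D_B^{s_B}\leq CE_B+C\one[r_B>K]$.

We now take $r=2r_0(l+1)$ with $l=0,1,\ldots$, and put $G_l:=\sum_{r_B<r}\E E_B$. The number of blocks with $r_B\leq r+r_0$ is at most $C(l+1)^d|A|$. Once $\delta_1$ is small, we have shown that
\begin{equation}\label{eq:step}
\begin{split}
\frac{F(H)-\F(\Gamma)}{R^d}\leq{}&-c_0G_l+C_0(G_{l+1}-G_l)\\
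&+C(l+1)^d\big(\delta_1+\one[2r_0(l+2)>K]\big)|A|\,,
\end{split}
\end{equation}
with constants independent of $l,k,K$ and $R$. This remains true when $I$ contains all cells.

\emph{Step 4. Averaging over $r$.} We remove the term with $C_0$ by a variant of the familiar hole-filling argument. Define $\vartheta$ by $C_0(\vartheta^{-1}-1)=c_0/2$, and average \eqref{eq:step} with the weights $\pi_l=(1-\vartheta)\vartheta^l$. We have
\[
\sum_l\pi_l(G_{l+1}-G_l)\leq(\vartheta^{-1}-1)\sum_l\pi_lG_l\,,\qquad\sum_l\pi_lG_l\geq\sum_B\vartheta^{r_B}\,\E E_B\,.
\]
The average of the last term in \eqref{eq:step} is at most $\delta|A|$ if we choose first $K$ and $k$ large, and then $R$ large and $T$ close to $T_*$. This proves \eqref{eq:surgery} with $c_1=c_0/2$.
\end{proof}

To find sign patterns $s$ we use the following elementary fact. A \emph{line} in $\Lat$ is a closed loop parallel to a coordinate axis, and a \emph{plaquette} is an elementary square.

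\begin{lemma}\label{cut}
Let $\Omega$ be a set of edges of $\Lat$ that contains an even number of edges of each plaquette and, for each direction, of some line in that direction. Then there is $s:\Lat\to\{\pm1\}$ such that $\Omega$ is the set of edges along which $s$ changes.
\end{lemma}

\begin{proof}
The plaquettes and these $d$ lines generate all cycles modulo 2. So the parity of the number of edges of $\Omega$ on a path depends only on its end points.
\end{proof}

Call $X\subset\Lat$ \emph{$*$-connected} if any two of its points are joined within $X$ by steps of length one in the maximum norm. Let $\hat m_B:=\max\{-1,\min\{1,2m_B/M_*\}\}$ and
\[
W_B:=\sum_{B'\text{ neighbor of }B}(1-\hat m_B\hat m_{B'})\geq0\,,\qquad W_X:=\sum_{B\in X}W_B\,.
\]
We have $W_B\leq CE_B$ by Lemma \ref{blocks}(c). The second estimate says that a small reward for $W_X$ hardly lowers the free energy.

\begin{proposition}\label{stable}
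There is $\gamma>0$ with the following property. Let $\delta>0$, let $R$ be large enough and $T$ close enough to $T_*$. Then for all $n\geq n_0$ and all non-empty $*$-connected $X\subset\Lat$, the operator
\[
H_X:=H-\gamma R^dW_X-R^{-1}\sum_{B:\,\dist(B,X)\leq1}N_B
\]
satisfies $F(H_X)\geq F(H)-\delta R^d|X|$.
\end{proposition}

\begin{proof}
Let $K$ and $k$ be given by Proposition \ref{surgery}, for a number $\delta'$ in place of $\delta$ to be chosen later.

\emph{Step 1. Exploring the contour.} Suppose that every block carries a hidden mark $+$, $-$ or $0$. A \emph{defect} is a block marked $0$, or an end point of an edge whose ends are marked $+$ and $-$. Start with $A=X$. Reveal the marks of all blocks within distance $K$ of $A$, add to $A$ all defects that can be recognized from the revealed marks, and repeat until $A$ stops growing. If now $|A|\geq n$, add to $A$ the $d$ lines through a fixed point of $X$, and continue until $A$ again stops growing.

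The \emph{outcome} $\lambda$ consists of the revealed set $Q=\{B:r_B\leq K\}$ and its marks. It determines $A$. The set $Q$ is connected by edges. If $D$ is the number of defects found, then
\begin{equation}\label{eq:size}
|A|\leq(d+1)(|X|+D)\,,\qquad|Q|\leq(2K+1)^d|A|\,.
\end{equation}

Read the mark $0$ as $+$ for the moment, and let $\Omega$ be the set of edges within $Q$ whose ends have different marks. Each of them has an end point in $A$. A plaquette containing such an edge thus lies in $Q$, and so it contains an even number of them. If lines were added to $A$, they lie in $Q$ and also contain an even number. If not, then $|A|<n\leq n^{d-1}$, and in each direction some line misses $A$. So Lemma \ref{cut} gives a function $s$, constant along the edges with no end point in $A$. Since $Q$ is connected, we can choose its overall sign so that $s$ agrees with the marks on $Q\setminus A$.

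\emph{Step 2. Localization.} Fix smooth functions on $\R$ with $\chi_+^2+\chi_-^2+\chi_0^2=1$, where $\chi_\pm$ is supported in $\{\pm m>0\}$ and $\chi_0$ in $\{|m|<M_*/2\}$. For an outcome $\lambda$ with marks $\lambda_B$, put $\chi_\lambda=\prod_{B\in Q_\lambda}\chi_{\lambda_B}(m_B)$. Every marking of all of $\Lat$ extends exactly one outcome, and whether $B$ is revealed does not depend on the mark of $B$. Summing over all markings, we find
\[
\sum_\lambda\chi_\lambda^2=1\,,\qquad\sum_\lambda3^{-|Q_\lambda|}=1\,,\qquad\sum_\lambda\Big|\frac{\partial\chi_\lambda}{\partial m_B}\Big|^2\leq C\sum_{\lambda:\,B\in Q_\lambda}\chi_\lambda^2\,.
\]

Let $\Gamma$ be the Gibbs state of $H_X$, and write $\chi_\lambda\Gamma\chi_\lambda=w_\lambda\Gamma_\lambda$ with normalized states $\Gamma_\lambda$. These are admissible, and $\E_\lambda$ will refer to them. We have $\Gamma=\sum_\lambda\Gamma^{1/2}\chi_\lambda^2\Gamma^{1/2}$, and the summands have the same non-zero eigenvalues as $w_\lambda\Gamma_\lambda$. The upper bound on the entropy of a mixture \cite{W} therefore gives
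\[
\Ent(\Gamma)\leq\sum_\lambda w_\lambda\big(\Ent(\Gamma_\lambda)-\log w_\lambda\big)\leq\sum_\lambda w_\lambda\big(\Ent(\Gamma_\lambda)+|Q_\lambda|\log3\big)\,.
\]
By the IMS formula, \eqref{eq:grad} and Lemma \ref{blocks}(a), we conclude that
\begin{equation}\label{eq:leaves}
F(H_X)\geq\sum_\lambda w_\lambda\Big[\F(\Gamma_\lambda)-\gamma R^d\,\E_\lambda W_X-CR^{d-1}\sum_{B\in Q_\lambda}(1+\E_\lambda E_B)\Big]\,.
\end{equation}

\emph{Step 3. Conclusion.} Fix $\lambda$ with $w_\lambda>0$ and put $\Sigma=\sum_B\vartheta^{r_B}\,\E_\lambda E_B$. By Step 1, Proposition \ref{surgery} applies to $\Gamma_\lambda$. Since $X\subset A$, we have $\E_\lambda W_X\leq C\Sigma$. By Lemma \ref{blocks}(c), every defect found has $E_B\geq c$ almost surely in $\Gamma_\lambda$, so $D\leq C\Sigma$. Using \eqref{eq:size}, we see that the square bracket in \eqref{eq:leaves} is at least $F(H)$ plus $R^d$ times
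\[
\big(c_1-C\gamma-C\vartheta^{-K}R^{-1}\big)\Sigma-C\big(\delta'+(2K+1)^dR^{-1}\big)\big(|X|+\Sigma\big)\,.
\]
Fix $\gamma$ with $C\gamma\leq c_1/2$. Then choose $\delta'$ small, which determines $K$, and finally $R$ large. The last expression is then at least $-\delta|X|$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $\Prob$ and $\E$ refer to the Gibbs state of $H$. Let $z_B=1$ if $m_B\geq0$, and $z_B=-1$ otherwise. Call $B$ \emph{bad} if $z_B\neq z_{B'}$ for some neighbor $B'$. A bad block has $W_B\geq1$.

We first estimate the probability of a contour. Let $X$ be $*$-connected, $W=\gamma R^dW_X$ and $\tau=1/(T_*+1)$. We may assume that $T\leq T_*+1$, so that $\tau\leq\min\{1,\beta\}$. By \eqref{eq:grad},
\[
|\nabla W|^2\leq CR^{-2}\sum_{B:\,\dist(B,X)\leq1}N_B\,.
\]
Thus $H(t)\geq H_X$ for $0\leq t\leq\tau$ and large $R$. Proposition \ref{holder} and Proposition \ref{stable} with $\delta=\gamma/2$ now yield
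\begin{equation}\label{eq:peierls}
\Prob(\text{all blocks of $X$ are bad})\leq e^{-\tau\gamma R^d|X|}\big\langle e^{\tau W}\big\rangle\leq e^{-\tau\gamma R^d|X|/2}\,.
\end{equation}

The next step is the usual counting of contours. Suppose that $z_B\neq z_0$. We claim that some $*$-connected set $X$ of bad blocks lies within distance $|X|$ of $B$ or of $0$. Split the bad blocks into $*$-connected components. For a component $X$, let $\Omega_X$ be the set of edges within $X$ along which $z$ changes. Each edge along which $z$ changes belongs to one of these sets, and those on a given plaquette belong to the same one. So every $\Omega_X$ contains an even number of edges of each plaquette. A fixed path from $0$ to $B$ contains an odd number of edges of some $\Omega_X$.

If this component has $|X|\geq n/2$, the claim is trivial. Otherwise $X$ lies in a cube with at most $|X|$ blocks per side, and Lemma \ref{cut} applies to $\Omega_X$. The resulting function $s$ satisfies $s_B\neq s_0$. It is constant on the complement of the cube, which is connected because $d\geq2$. So $B$ or $0$ lies in the cube, and the claim follows.

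There are at most $C^j$ $*$-connected sets of size $j$ that contain a given block. Hence \eqref{eq:peierls} implies
\begin{equation}\label{eq:order}
\Prob(z_B\neq z_0)\leq2\sum_{j\geq1}(2j+1)^d\,C^je^{-\tau\gamma R^dj/2}\,,
\end{equation}
which tends to zero as $R\to\infty$, uniformly in $B$ and $n$.

It remains to identify the densities. Let $0<\delta<1$, and apply Proposition \ref{surgery} to the Gibbs state of $H$ with $A=\Lat$. This gives $c_1\sum_B\E E_B\leq\delta|\Lat|$. Write $u^+=(a_*,b_*)$ and $u^-=(b_*,a_*)$, and use the $\ell^1$ norm on $\R^2$. By Lemma \ref{blocks}(b), \eqref{eq:pq} and Jensen's inequality,
\[
\frac1{|\Lat|}\sum_B\E\,\Big|\av_{i\in B}(a_i,b_i)-u^{z_B}\Big|\leq C\sqrt\delta\,.
\]
The average of $(a_i,b_i)$ over all cells equals $(N_\up,N_\dn)/|\Lambda|$. Therefore
\[
\E\,\Big|\frac{(N_\up,N_\dn)}{|\Lambda|}-u^{z_0}\Big|\leq C\sqrt\delta+2M_*\max_B\Prob(z_B\neq z_0)\,.
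\]
The left side is at least the left side of \eqref{eq:main}, since arranging two pairs in decreasing order does not increase their distance. By \eqref{eq:order}, the right side is at most $\eta$ if we choose first $\delta$ small, and then $R$ large and $T$ close to $T_*$. This completes the proof. \qed

\begin{remark}
The long range of the repulsion makes the cost of localization small compared with the energy of a domain wall. The discreteness of the symmetry gives the wall a positive energy per unit area. Our argument therefore says nothing about short-range forces in a dilute gas, or about interactions invariant under spin rotations. Proposition \ref{holder} needs neither assumption.
\end{remark}

\begin{thebibliography}{DMPV}

\bibitem[A]{A} S. Agmon, \textit{Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.

\bibitem[BKU]{BKU} C. Borgs, R. Koteck\'y, D. Ueltschi, \textit{Low temperature phase diagrams for quantum perturbations of classical spin systems}. Comm. Math. Phys. \textbf{181} (1996), 409--446.

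\bibitem[BZ]{BZ} A. Bovier, M. Zahradn\'{\i}k, \textit{The low-temperature phase of Kac--Ising models}. J. Stat. Phys. \textbf{87} (1997), 311--332.

\bibitem[CPi]{CPi} M. Cassandro, P. Picco, \textit{Existence of a phase transition in a continuous quantum system}. J. Stat. Phys. \textbf{103} (2001), 841--856.

\bibitem[CPr]{CPr} M. Cassandro, E. Presutti, \textit{Phase transitions in Ising systems with long but finite range interactions}. Markov Process. Related Fields \textbf{2} (1996), 241--262.

\bibitem[DFF]{DFF} N. Datta, R. Fern\'andez, J. Fr\"ohlich, \textit{Low-temperature phase diagrams of quantum lattice systems. I}. J. Stat. Phys. \textbf{84} (1996), 455--534.

\bibitem[DMPV]{DMPV} A. De Masi, I. Merola, E. Presutti, Y. Vignaud, \textit{Coexistence of ordered and disordered phases in Potts models in the continuum}. J. Stat. Phys. \textbf{134} (2009), 243--306.

\bibitem[FLS]{FLS} R. L. Frank, E. H. Lieb, R. Seiringer, \textit{Number of bound states of Schr\"odinger operators with matrix-valued potentials}. Lett. Math. Phys. \textbf{82} (2007), 107--116. arXiv:0710.1877.

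\bibitem[FL]{FL} J. Fr\"ohlich, E. H. Lieb, \textit{Phase transitions in anisotropic lattice spin systems}. Comm. Math. Phys. \textbf{60} (1978), 233--267.

\bibitem[GH]{GH} H.-O. Georgii, O. H\"aggstr\"om, \textit{Phase transition in continuum Potts models}. Comm. Math. Phys. \textbf{181} (1996), 507--528.

\bibitem[HLS]{HLS} C. Hainzl, M. Lewin, J. P. Solovej, \textit{The thermodynamic limit of quantum Coulomb systems. Part II. Applications}. Adv. Math. \textbf{221} (2009), 488--546.

\bibitem[I]{I} D. Ioffe, \textit{A note on the quantum Widom--Rowlinson model}. J. Stat. Phys. \textbf{106} (2002), 375--384.

\bibitem[LL]{LL} J. L. Lebowitz, E. H. Lieb, \textit{Phase transition in a continuum classical system with finite interactions}. Phys. Lett. A \textbf{39} (1972), 98--100.

\bibitem[LMP]{LMP} J. L. Lebowitz, A. Mazel, E. Presutti, \textit{Liquid-vapor phase transitions for systems with finite-range interactions}. J. Stat. Phys. \textbf{94} (1999), 955--1025.

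\bibitem[LP]{LP} J. L. Lebowitz, O. Penrose, \textit{Rigorous treatment of the van der Waals--Maxwell theory of the liquid-vapor transition}. J. Math. Phys. \textbf{7} (1966), 98--113.

\bibitem[Le]{Le} M. Lewin, \textit{Geometric methods for nonlinear many-body quantum systems}. J. Funct. Anal. \textbf{260} (2011), 3535--3595.

\bibitem[L]{L} E. H. Lieb, \textit{Quantum-mechanical extension of the Lebowitz--Penrose theorem on the van der Waals theory}. J. Math. Phys. \textbf{7} (1966), 1016--1024.

\bibitem[MZB]{MZB} P. Massignan, M. Zaccanti, G. M. Bruun, \textit{Polarons, dressed molecules and itinerant ferromagnetism in ultracold Fermi gases}. Rep. Prog. Phys. \textbf{77} (2014), 034401.

\bibitem[R1]{R1} D. Ruelle, \textit{Existence of a phase transition in a continuous classical system}. Phys. Rev. Lett. \textbf{27} (1971), 1040--1041.

\bibitem[R2]{R2} D. Ruelle, \textit{Statistical mechanics. Rigorous results}. Benjamin, New York, 1969.

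\bibitem[S]{S} B. Simon, \textit{Trace ideals and their applications}. Second edition, Amer. Math. Soc., Providence, RI, 2005.

\bibitem[Si]{Si} D. Singer, \textit{Stable orbits and bifurcation of maps of the interval}. SIAM J. Appl. Math. \textbf{35} (1978), 260--267.

\bibitem[St]{St} E. C. Stoner, \textit{Collective electron ferromagnetism}. Proc. Roy. Soc. London A \textbf{165} (1938), 372--414.

\bibitem[T]{T} H. Tasaki, \textit{Physics and mathematics of quantum many-body systems}. Springer, 2020.

\bibitem[W]{W} A. Wehrl, \textit{General properties of entropy}. Rev. Mod. Phys. \textbf{50} (1978), 221--260.

\bibitem[YL]{YL} C. Yin, A. Lucas, \textit{Robust symmetry breaking in gapless quantum magnets}. Preprint (2026), arXiv:2603.13212.

\end{thebibliography}

\end{document}
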